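\documentclass[10pt]{article}

\usepackage{amssymb, amsthm, mathtools, microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\St}{St}

\title{Diagonals, contractions, and flag surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Avramidi, Okun, and Schreve proved an inequality for the $\F_2$-$L^2$-Betti numbers of a right-angled Coxeter group $W_L$ under contraction of an edge of $L$.
Combining it with a long analysis of minimal triangulations, they computed the $L^2$-Betti numbers of $W_L$ for flag tori.
We give short proofs of both results.
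For the second, we use an induction over all flag complexes, in which one either adds a diagonal to a $4$-cycle or contracts an edge.
It applies to every closed surface, and so proves a conjecture of Davis and Okun.
\end{abstract}

\section{Introduction}

A theorem of Fogelsanger \cite{f88} says that the $1$-skeleton of a triangulated closed surface is generically rigid in $\mathbb{R}^3$.
Rigidity is preserved when a suitable edge contraction is reversed \cite{w90}, so one could try to prove this by examining the triangulations with no contractible edges.
Fogelsanger instead enlarged the class of complexes, so that the induction never gets stuck.
In this paper, we apply the same principle to $L^2$-Betti numbers.

Let $L$ be a finite flag complex.
The right-angled Coxeter group $W_L$ is generated by the vertices of $L$, subject to the relations that they are involutions and that adjacent vertices commute.
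For each field $\F$, it has $\F$-$L^2$-Betti numbers $b^{(2)}_*(W_L;\F)$, which for $\F=\Q$ are the usual $L^2$-Betti numbers.
We recall the definition in Section~\ref{s:betti}.
Davis and Okun conjectured that if $L$ is a closed orientable surface, then the $L^2$-Betti numbers of $W_L$ vanish outside of degree $2$ \cite[Conjecture 11.5.1]{do01}.
The case of the sphere is proved in \cite{do01}.

Recently, Avramidi, Okun, and Schreve used a double branched cover to compare $L$ with the complex $L/e$ obtained by contracting an edge.

\begin{theorem}[{\cite[Theorem 1.1]{aos26}}]\label{t:contraction}
Suppose that $L$ and $L/e$ are flag, and that $b^{(2)}_i(W_{\Lk e};\F_2)=0$ for all $i$.
Then $b^{(2)}_i(W_L;\F_2)\le b^{(2)}_i(W_{L/e};\F_2)$ for all $i$.
\end{theorem}

This reduces the computation for a given surface to its minimal flag triangulations, those in which every edge lies on a full $4$-cycle.
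They carried it out for the projective plane, using a known list of the minimal triangulations, and for the torus \cite[Theorems 1.2 and 1.3]{aos26}.
The torus takes up most of their paper.
It requires a study of several kinds of annuli, and separate arguments for vertices of degree $4$, $5$, and $6$.

We prove the following, which contains both computations, as well as the conjecture of Davis and Okun.

\begin{theorem}\label{t:surface}
Let $L$ be a flag triangulation of a closed connected surface, and let $\F$ be a field.
Then
\[
b^{(2)}_2(W_L;\F)=1-\frac{\chi(L)}{2}
\qquad\text{and}\qquad
b^{(2)}_i(W_L;\F)=0 \text{ for } i\ne 2.
\]
In particular, $b^{(2)}_2(W_L;\F)$ is $1$ for the torus and $1/2$ for the projective plane.
\end{theorem}

As in \cite{aos26}, the main point is the vanishing of $b^{(2)}_1(W_L;\F_2)$.
The only feature of a surface that we use for this is that it has a nonzero class in $H^2$ which dies when any vertex is removed.
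So it is enough to prove:

\begin{theorem}\label{t:detect}
Let $L$ be a flag complex and $0\ne\alpha\in H^2(L;\F_2)$.
Then there is a full subcomplex $J\subset L$ with $\alpha|_J\ne0$ and $b^{(2)}_1(W_J;\F_2)=0$.
\end{theorem}

Since $L$ is now arbitrary, a full $4$-cycle is no longer an obstacle: we add a diagonal to it.
If there are no full $4$-cycles, we contract an edge.
Both moves kill a single element of $W_L$, and one cocycle computation handles both.
Minimal triangulations never appear.

Section~\ref{s:betti} lists the facts about skew fields that we quote, and derives a comparison lemma from them.
In Section~\ref{s:contraction}, we deduce Theorem~\ref{t:contraction} from this lemma and the Mayer--Vietoris sequence, without constructing a branched cover.
Theorems~\ref{t:detect} and~\ref{t:surface} are proved in Sections~\ref{s:rigid} and~\ref{s:surface}, which do not depend on Section~\ref{s:contraction}.

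\section{\texorpdfstring{$L^2$-Betti numbers of right-angled Coxeter groups}{L2-Betti numbers of right-angled Coxeter groups}}\label{s:betti}

All simplicial complexes are finite, and we count the empty complex as a simplex.
Thus a flag complex is either a simplex or has two non-adjacent vertices.

We refer to \cite{dbook} for Coxeter groups.
If $s$ and $t$ are non-adjacent vertices of $L$, then $st$ has infinite order in $W_L$.
If $K\subset L$ is full, then $W_K$ is a subgroup of $W_L$.
The commutator subgroup $C_L$ of $W_L$ is torsion-free, and $W_L/C_L$ is the $\F_2$-vector space with basis the vertices of $L$.
We write $n_L=[W_L:C_L]$.
The Davis complex $\Sigma_L$ is a contractible cube complex with vertex set $W_L$ and all vertex links isomorphic to $L$, and $C_L$ acts on it freely and cocompactly.

The group $C_L$ is residually torsion-free nilpotent, so $\F C_L$ embeds in its Linnell (or Hughes-free) skew field $D_{\F C_L}$, see \cite[Sections 2 and 3]{aos25}.
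One defines
\[
b^{(2)}_i(W_L;\F)=\frac{1}{n_L}\dim H_i(C_L;D_{\F C_L})=\frac{1}{n_L}\dim H^i(C_L;D_{\F C_L}).
\]
Dimensions are always taken over the skew field.
The two above agree because the cochain complex is dual to the chain complex $D_{\F C_L}\otimes_{\F C_L}C_*(\Sigma_L;\F)$.
We quote three general facts.

\begin{itemize}
\item (Universality) \cite[Corollary 1.3]{j21}
For any ring homomorphism from $\F C_K$ to a skew field $E$,
\[
\dim H^i(C_K;E)\ge n_K\, b^{(2)}_i(W_K;\F).
\]

\item (Subgroups) \cite[Section 2]{aos25}
An injective homomorphism $C_K\to C_L$ extends to an embedding $D_{\F C_K}\to D_{\F C_L}$.
So in this case, the inequality above is an equality for $E=D_{\F C_L}$.

\item (Fibering) \cite{k20}, \cite[Theorem B with $n=1$]{f24}
Suppose $W_L$ is infinite.
Then $b^{(2)}_1(W_L;\F)=0$ if and only if some finite index subgroup of $W_L$ maps onto $\Z$ with finitely generated kernel.
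(The cited theorems apply because $W_L$ is virtually RFRS \cite{a08}.)
In particular, the vanishing of $b^{(2)}_1(W_L;\F)$ is independent of $\F$.
\end{itemize}

Until Section~\ref{s:surface}, we work over $\F_2$ and write $D_L=D_{\F_2C_L}$.
In order to compute with $W_L$ rather than $C_L$, we use the $W_L$-module
\[
M_L=\F_2W_L\otimes_{\F_2C_L}D_L=\bigoplus_{wC_L\in W_L/C_L} w\otimes D_L .
\]
It is a right $D_L$-vector space of dimension $n_L$.
An element $c\in C_L$ acts on the summand $w\otimes D_L$ as left multiplication of $D_L$ by $w^{-1}cw$.

\begin{lemma}\label{l:compare}
Let $K$ and $L$ be flag complexes.
\begin{enumerate}
\item If $g\in W_L$ has infinite order, then $g-1$ acts bijectively on $M_L$.
\item If $W_K$ acts on $M_L$ through a homomorphism $\phi\colon W_K\to W_L$, then
\[
b^{(2)}_i(W_K;\F_2)\le \frac{1}{n_L}\dim H^i(W_K;M_L).
\]
\item Equality holds in (2) if $K$ is a full subcomplex of $L$ and $\phi$ is the inclusion.
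\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $1\ne g^2\in C_L$, so $g^2-1$ acts on each summand as a nonzero element of $D_L$.
Hence $g^2-1=(g-1)^2$ is bijective, and so is $g-1$.

(2) Since $\phi(C_K)\subset C_L$, universality applies to each of the $n_L$ summands.
Together with Shapiro's lemma, this gives
\[
n_Ln_K\,b^{(2)}_i(W_K;\F_2)\le\dim H^i(C_K;M_L)=\dim H^i(W_K;\F_2[W_K/C_K]\otimes_{\F_2}M_L).
\]
Since $W_K/C_K$ is a $2$-group, $\F_2[W_K/C_K]$ has a filtration whose $n_K$ successive quotients are the trivial module $\F_2$ (compare \cite[Lemma 4.1]{blls14}).
By the long exact sequences, the right side is at most $n_K\dim H^i(W_K;M_L)$.

(3) The group $W_K$ permutes the summands of $M_L$, and each has stabilizer $W_K\cap C_L=C_K$.
So $M_L$ is a direct sum of $n_L/n_K$ modules, each induced from a $C_K$-module $w\otimes D_L$.
The homomorphism $C_K\to C_L$, $c\mapsto w^{-1}cw$, is injective.
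By Shapiro's lemma and the subgroup property, each induced module therefore contributes $n_K\,b^{(2)}_i(W_K;\F_2)$ to $\dim H^i(W_K;M_L)$.
\end{proof}

Part (2) is an algebraic form of the idea, due to \cite{aos26}, of combining universality with the behavior of mod $2$ homology in double covers.

\section{Edge contractions}\label{s:contraction}

Let $e$ be an edge of $L$ with endpoints $s$ and $t$.
The complex $L/e$ consists of the images of the simplices of $L$ when $s$ and $t$ are identified to a new vertex $q$.
We will use the fact that if a flag complex is a union of full subcomplexes $J_1$ and $J_2$, then its Coxeter group is $W_{J_1}*_{W_{J_1\cap J_2}}W_{J_2}$.

\begin{proof}[Proof of Theorem~\ref{t:contraction}]
Let $\phi\colon W_L\to W_{L/e}$ send $s$ and $t$ to $q$ and fix the other generators.
We take all cohomology with coefficients in $M_{L/e}$.
By Lemma~\ref{l:compare}, it is enough to show that $\phi^*\colon H^*(W_{L/e})\to H^*(W_L)$ is an isomorphism.

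Put $Y=L-\{s,t\}$, $A=\Lk s-t$, $B=\Lk t-s$, and $K=A\cap B=\Lk e$.
Since $L/e$ is flag, $A\cup B=\Lk q$ is full in $Y$, and hence $N=\St s\cup\St t$ is full in $L$.
So $\phi$ is a map of amalgams
\[
W_Y*_{W_{A\cup B}}W_N\longrightarrow W_Y*_{W_{A\cup B}}W_{\St q}.
\]
By Mayer--Vietoris and the five lemma, we only need to consider its restriction $W_N\to W_{\St q}$.
These groups split further:
\[
W_N=W_{s*A}*_{W_{s*K}}W_{e*K}*_{W_{t*K}}W_{t*B},
\qquad
W_{\St q}=W_{q*A}*_{W_{q*K}}W_{q*B}.
\]
By the hypothesis and Lemma~\ref{l:compare}(3), $H^*(W_K)=0$.
The groups $W_{s*K}$, $W_{e*K}$, $W_{t*K}$, and $W_{q*K}$ have $W_K$ as a direct factor, so by Hochschild--Serre their cohomology also vanishes.
Hence restriction gives isomorphisms
\[
H^*(W_N)\cong H^*(W_{s*A})\oplus H^*(W_{t*B}),
\qquad
H^*(W_{\St q})\cong H^*(W_{q*A})\oplus H^*(W_{q*B}).
\]
Since $\phi$ maps $W_{s*A}$ and $W_{t*B}$ isomorphically onto $W_{q*A}$ and $W_{q*B}$, the theorem follows.
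\end{proof}

\section{Rigid subcomplexes}\label{s:rigid}

We borrow a word from the theory of frameworks, though we use no results from it.

\begin{Definition}
A flag complex $J$ is \emph{rigid} if $b^{(2)}_1(W_J;\F_2)=0$.
\end{Definition}

By Lemma~\ref{l:compare}(3), a full subcomplex $J\subset L$ is rigid if and only if $H^1(W_J;M_L)=0$.
That is, every map $c\colon W_J\to M_L$ with $c(xy)=c(x)+xc(y)$ has the form $c(x)=(x-1)m$ for some $m\in M_L$.

We need two lemmas.
They play the roles of the gluing lemma and of Whiteley's vertex splitting lemma \cite{w90} for frameworks, and their proofs are cocycle arguments of the kind used by Peterson and Thom \cite{pt11}.
The first is related to the sated subcomplexes of \cite{aos26}.

\begin{lemma}\label{l:hull}
Let $s$ and $t$ be non-adjacent vertices of a flag complex $L$.
Among the rigid full subcomplexes containing $s$ and $t$, there is one which contains all the others.
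Moreover, it contains $\Lk s\cap\Lk t$.
\end{lemma}

\begin{proof}
Let $J_0$ be the full subcomplex spanned by $s$, $t$, and $\Lk s\cap\Lk t$.
The infinite cyclic group $\langle st\rangle$ is normal in $W_{J_0}$, and $H^*(\langle st\rangle;M_L)=0$ by Lemma~\ref{l:compare}(1).
By the inflation-restriction sequence, $J_0$ is rigid.

It remains to show that the full subcomplex $R$ spanned by all rigid full subcomplexes $J$ containing $s$ and $t$ is rigid.
A cocycle $c\colon W_R\to M_L$ is given on each $W_J$ by $c(x)=(x-1)m_J$.
Then $m_J=(st-1)^{-1}c(st)$ does not depend on $J$.
Since the groups $W_J$ generate $W_R$, $c$ is a coboundary.
\end{proof}

The next lemma is a degree one version of the edge removal argument of \cite{aos25} and of Theorem~\ref{t:contraction}.

\begin{lemma}\label{l:move}
Let $s$ and $t$ be distinct vertices of a flag complex $L$ such that $\Lk s\cap\Lk t$ is not a simplex.
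Modify the $1$-skeleton of $L$ by joining $s$ to $t$ if they are not adjacent, and by identifying them if they are.
Let $L'$ be the flag complex on the resulting graph.
If $L'$ is rigid, then so is $L$.
\end{lemma}

\begin{proof}
The kernel of the natural surjection $\phi\colon W_L\to W_{L'}$ is normally generated by one element $g$, which is $(st)^2$ in the first case and $st$ in the second.
Choose non-adjacent vertices $u,v\in\Lk s\cap\Lk t$, and put $h=uv$.
Then $h$ commutes with $g$, and $\phi(h)$ has infinite order, since $u$ and $v$ are still non-adjacent in $L'$.

Let $c\colon W_L\to M_{L'}$ be a cocycle.
As $g$ acts trivially on $M_{L'}$,
\[
c(g)+c(h)=c(gh)=c(hg)=c(h)+hc(g).
\]
So $c(g)=0$ by Lemma~\ref{l:compare}(1).
Since $c(xgx^{-1})=xc(g)$ and $c$ is additive on $\ker\phi$, it follows that $c$ vanishes on $\ker\phi$.
Hence $c$ descends to $W_{L'}$, where it is a coboundary.
Thus $H^1(W_L;M_{L'})=0$, and $L$ is rigid by Lemma~\ref{l:compare}(2).
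\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:detect}]
Suppose the theorem is false.
Among the counterexamples $(L,\alpha)$ with the fewest vertices, choose one with the most edges.
So $\alpha\ne0$, but $\alpha$ vanishes on every rigid full subcomplex.
In particular, $L$ is not rigid.
Also,
\begin{equation}\label{e:proper}
\alpha|_J=0\text{ for every full subcomplex }J\ne L,
\end{equation}
since otherwise $(J,\alpha|_J)$ would be a counterexample with fewer vertices.

\medskip\noindent
\emph{Step 1: $L$ has no full $4$-cycle.}
Suppose $s$ and $t$ are opposite vertices of a full $4$-cycle.
Then $K=\Lk s\cap\Lk t$ is not a simplex.
Join $s$ to $t$ by a new edge $e$, and let $L'=L\cup(e*K)$ be the resulting flag complex.
For a full subcomplex $J\subset L$, let $J'$ denote the full subcomplex of $L'$ with the same vertices.

Let $R$ be the largest rigid full subcomplex of $L$ containing $s$ and $t$, given by Lemma~\ref{l:hull}.
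Since $K\subset R$, we have $L'=L\cup R'$ and $L\cap R'=R$.
Since $\alpha|_R=0$, the Mayer--Vietoris sequence gives a class $\alpha'\in H^2(L';\F_2)$ with
\[
\alpha'|_L=\alpha\qquad\text{and}\qquad\alpha'|_{R'}=0.
\]
The complex $L'$ has the same vertices as $L$ and more edges, so $(L',\alpha')$ is not a counterexample.
Thus $\alpha'|_{J'}\ne0$ for some rigid full subcomplex $J'\subset L'$.
It contains both $s$ and $t$, as otherwise $J=J'$ would be a rigid full subcomplex of $L$ with $\alpha|_J\ne0$.
So $J'=J\cup(e*(K\cap J))$.

If $K\cap J$ is not a simplex, then $J$ is rigid by Lemma~\ref{l:move}.
Hence $J\subset R$ and $J'\subset R'$, so $\alpha'|_{J'}=0$, a contradiction.

If $K\cap J$ is a simplex, then $J\ne L$, so $\alpha|_J=0$ by \eqref{e:proper}.
When this simplex is empty $J'=J\cup e$, and otherwise $J'$ collapses onto $J$.
Either way $H^2(J',J;\F_2)=0$, so again $\alpha'|_{J'}=0$, a contradiction.

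\medskip\noindent
\emph{Step 2: The link of every edge of $L$ is a simplex.}
Suppose $s$ and $t$ are adjacent and $\Lk s\cap\Lk t$ is not a simplex.
Identify them to a vertex $q$, let $L'$ be the flag complex of Lemma~\ref{l:move}, and let $\pi\colon L\to L'$ be the natural simplicial map.

We claim that the preimage of each nonempty closed simplex of $L'$ is contractible.
If the simplex does not contain $q$, then its preimage is a simplex.
The preimage of $q*\sigma$ is the full subcomplex spanned by $s$, $t$, and $\sigma$, and each vertex of $\sigma$ is adjacent to $s$ or to $t$.
If $\sigma$ had a vertex $a$ not adjacent to $t$ and a vertex $b$ not adjacent to $s$, then $a,s,t,b$ would be a full $4$-cycle.
So by Step 1, the preimage is a cone with apex $s$ or $t$, which proves the claim.

By Mayer--Vietoris and induction on the number of simplices, it follows that
\[
\pi^*\colon H^*(J;\F_2)\to H^*(\pi^{-1}J;\F_2)
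\]
is an isomorphism for every subcomplex $J\subset L'$.
In particular, $\alpha=\pi^*\alpha'$ for some $\alpha'\ne0$.
As $L'$ has fewer vertices than $L$, $\alpha'$ is nonzero on some rigid full subcomplex $J\subset L'$.
Then $\alpha$ is nonzero on the full subcomplex $\pi^{-1}J$, which must be all of $L$ by \eqref{e:proper}.
So $L'=J$ is rigid, and by Lemma~\ref{l:move} so is $L$, a contradiction.

\medskip
By Step 2, each edge of $L$ lies in exactly one maximal simplex.
On each maximal simplex, a cocycle representing $\alpha$ is the coboundary of a $1$-cochain.
These $1$-cochains are defined on disjoint sets of edges, so they combine to a $1$-cochain on $L$.
Hence $\alpha=0$, and this contradiction proves the theorem.
\end{proof}

\section{Triangulations of surfaces}\label{s:surface}

We pass from degree one and $\F_2$ to the other degrees and fields in the same way as \cite{aos26}.
The Euler characteristic was computed by Akita \cite{a00}.

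\begin{proof}[Proof of Theorem~\ref{t:surface}]
The generator of $H^2(L;\F_2)$ vanishes on the complement of any point, and hence on every proper full subcomplex.
So $b^{(2)}_1(W_L;\F_2)=0$ by Theorem~\ref{t:detect}.
Since $L$ is not a simplex, $W_L$ is infinite, and the fibering theorem gives $b^{(2)}_1(W_L;\F)=0$ for every $\F$.

Let $D=D_{\F C_L}$, and fix $1\ne g\in C_L$.
The elements $g\pm1$ are invertible in $D$, so in particular $H_0(C_L;D)=0$.
A $3$-chain in $D\otimes_{\F C_L}C_*(\Sigma_L;\F)$ can be viewed as a $D$-valued function $z$ on the oriented $3$-cubes of $\Sigma_L$, with $z(x^{-1}\sigma)=z(\sigma)x$ for $x\in C_L$.
Every square lies in exactly two $3$-cubes, and if $z$ is a cycle, then its values on these two cubes agree up to sign.
Since $\Sigma_L$ is connected and its vertex links are connected surfaces, any two $3$-cubes are joined by a sequence of $3$-cubes in which consecutive ones share a square.
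Hence a cycle satisfies $z(\sigma)g=\pm z(\sigma)$ for all $\sigma$, and so is zero.
As $\Sigma_L$ is $3$-dimensional, we conclude that $b^{(2)}_i(W_L;\F)=0$ for all $i\ne2$.

Let $f_k$ be the number of $k$-simplices of $L$, so that $3f_2=2f_1$.
Counting the cubes of $\Sigma_L/C_L$, we get
\[
b^{(2)}_2(W_L;\F)=\frac{\chi(\Sigma_L/C_L)}{n_L}
=1-\frac{f_0}{2}+\frac{f_1}{4}-\frac{f_2}{8}
=1-\frac{f_0-f_1+f_2}{2}
=1-\frac{\chi(L)}{2}.\qedhere
\]
\end{proof}

\begin{remark}
The first paragraph of the proof applies to any flag complex with a nonzero class in $H^2(L;\F_2)$ that vanishes on all proper full subcomplexes, for example to a closed, strongly connected $2$-dimensional pseudomanifold.
For all such $L$, the group $W_L$ virtually algebraically fibers.
\end{remark}

\end{document}
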